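\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\hG}{\widehat G}
\newcommand{\oP}{\overline P}
\newcommand{\qd}{\mathbin{\triangleright}}
\DeclareMathOperator{\Hom}{Hom}
\setlist{itemsep=0pt,topsep=4pt}

\theoremstyle{plain}
\newtheorem{introtheo}{Theorem}
\renewcommand{\theintrotheo}{\Alph{introtheo}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conv}[theo]{Convention}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\title{Finite quandles distinguish links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
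\maketitle

\begin{abstract}
We prove that two oriented links with the same number of colourings by every finite quandle differ only by reversed mirror images of split factors. Darn\'e recently translated this conjecture into a question about profinite peripheral systems, and the case of knots follows from work of Biswas and Singh. We derive the general case from a rigidity theorem for links in integral homology spheres, which relies on Xu's theorem on lattices in $\mathrm{PSL}_2(\mathbb C)$. We also prove that the $2$-cocycle invariants of finite quandles classify oriented links, and that finite quotients distinguish knot groups from one another, but not link groups.
\end{abstract}

\section*{Introduction}

The fundamental quandle $Q_L$ of an oriented link $L\subset\mathbb S^3$ is very nearly a complete invariant \cite{Joy,Mat,FR}. It only fails to notice when a \emph{split factor} of $L$, that is, a maximal non-split sublink, is replaced by its reversed mirror image. In practice one uses $Q_L$ through the numbers $\#\Hom(Q_L,X)$ of colourings by finite quandles $X$. It was conjectured, for knots in \cite{CESY} and for links in \cite{Dar}, that these numbers retain everything that $Q_L$ knows. The purpose of this paper is to prove this conjecture.

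\paragraph{Main results}
Let $L$ be a link in a closed connected oriented $3$-manifold. We write $G$ for the group of its exterior, $P_i\subseteq G$ for the peripheral subgroup of the $i$-th component, and $m_i\in P_i$ for the oriented meridian. The \emph{profinite peripheral system} of $L$ is $(\hG,(\oP_i,m_i)_i)$, where $\oP_i$ is the closure of $P_i$ in the profinite completion $\hG$. An \emph{equivalence} with the system of a link $L'$ consists of a bijection between components, which we use to number them alike, a continuous isomorphism $\Phi:\hG\to\hG'$, and elements $g_i\in\hG'$ such that
\[
g_i^{-1}\Phi(\oP_i)g_i=\oP{}'_i\qquad\text{and}\qquad g_i^{-1}\Phi(m_i)g_i=m_i'.
\]

\begin{introtheo}\label{thmA}
For oriented links $L$ and $L'$ in $\mathbb S^3$, the following are equivalent:
\begin{enumerate}
\item $\#\Hom(Q_L,X)=\#\Hom(Q_{L'},X)$ for every finite quandle $X$.
\item The profinite completions of $Q_L$ and $Q_{L'}$ are continuously isomorphic.
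\item The profinite peripheral systems of $L$ and $L'$ are equivalent.
\item $Q_L$ and $Q_{L'}$ are isomorphic.
\item Up to isotopy, $L'$ is obtained from $L$ by replacing some split factors by their reversed mirror images.
\end{enumerate}
\end{introtheo}

The equivalence of the first three conditions is the main theorem of \cite{Dar}, applied to link quandles. What we prove is that they imply the last two. The remaining ambiguity disappears if colourings are counted with the weights of \cite{CJKLS}:

\begin{introtheo}\label{thmB}
Two oriented links in $\mathbb S^3$ are isotopic if and only if they have the same $2$-cocycle invariant for every finite quandle and every $2$-cocycle with values in a finite abelian group.
\end{introtheo}

For knots, this was conjectured in \cite{CDS}. Both theorems come from the following one, which says that every equivalence is geometric on the peripheral subgroups.

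\begin{introtheo}\label{thmC}
Let $L\subset Y$ and $L'\subset Y'$ be oriented links with irreducible exteriors in closed connected oriented $3$-manifolds, and let $Y$ be an integral homology sphere. For every equivalence $(\Phi,(g_i))$ of their profinite peripheral systems, there is a homeomorphism $f:(Y,L)\to(Y',L')$ which respects the exteriors and induces the map $g_i^{-1}\Phi(-)g_i$ on each $P_i$. It either preserves the orientations of $Y$ and of all components of $L$, or reverses all of them.
\end{introtheo}

Some hypothesis on $Y$ is needed, since the conclusion fails in $\mathbb S^2\times\mathbb S^1$ (Example~\ref{exS2S1}). Finally, we consider the completion with no peripheral data.

\begin{introtheo}\label{thmD}
If two knots in $\mathbb S^3$ have groups with isomorphic profinite completions, then their groups are isomorphic. In particular, if both knots are prime, they agree up to mirror image and reversal. On the other hand, there are two links in $\mathbb S^3$ whose groups are not isomorphic but have isomorphic profinite completions.
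\end{introtheo}

The assertion on prime knots answers a question of Boileau and Friedl \cite[Q.~1.3]{BF}.

\paragraph{Earlier work}
Our deepest input is Xu's theorem \cite{Xu2} that isomorphisms between profinite completions of lattices in $\mathrm{PSL}_2(\mathbb C)$ come from discrete ones (see also \cite{Hou}). It is a recent preprint, and we use it as a black box. It settles the case of hyperbolic links. We also use the profinite invariance of the JSJ decomposition \cite{WZ19,Wil2,Xu1}.

The closest work is that of Biswas and Singh \cite{BS}. They show that $\hG$, marked by the meridian and the closed subgroup generated by the longitude, determines a \emph{knot} up to reversed mirror image. Together with \cite{Dar}, this is Theorem~\ref{thmA} for knots. They also show that Eisermann's colouring polynomials classify oriented knots, which is essentially Theorem~\ref{thmB} for knots. Like them, we build homeomorphisms on the JSJ pieces and glue them together. The first assertion of Theorem~\ref{thmD} was known for torus knots \cite{BF}, graph knots \cite{Wil3} and hyperbolic knots \cite{Xu2}; we treat the remaining satellite knots.

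\paragraph{The difficulty for links}
On a Seifert piece, a profinite isomorphism may multiply the fibre and the base by arbitrary units of $\hZ$. This is the source of the non-rigid Seifert manifolds of Hempel \cite{Hem} and of the non-rigid graph manifolds of Wilkes \cite{Wil1}, whose JSJ graphs are bipartite. For a knot, such units are ruled out in \cite{BS} by means of the prime decomposition and of the piece containing the boundary. A link exterior has no such distinguished piece, and when all linking numbers vanish the longitudes give no homological constraint. Our main new step (Proposition~\ref{degree}) is a global argument: a unit other than $\pm1$ would produce an infinite path without backtracking in the JSJ tree, which is finite.

\paragraph{Outline of the paper}
In \S\ref{sec1} we fix notation and state the results that we use on profinite completions of $3$-manifold groups. In \S\ref{sec2} we cut a profinite isomorphism into local data, called a \emph{matching}, and give a criterion for a matching to come from a homeomorphism. In \S\ref{sec3} we show that the criterion holds when meridians are preserved, which proves Theorem~\ref{thmC}. Theorems~\ref{thmA} and~\ref{thmB} are proved in \S\ref{sec4}, and Theorem~\ref{thmD} in \S\ref{sec5}. An appendix lists some classical facts on profinite groups.

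\section{Link exteriors and their completions}\label{sec1}

This section sets up the JSJ decomposition of a link exterior in a homology sphere, and the linear algebra over $\hZ$ that we will perform on its tori.

\subsection{Pieces and tori}

\begin{conv}\label{conv}
Until \S\ref{secC}, $M$ is the exterior of a link $L$ in an oriented integral homology sphere $Y$. We assume that $M$ is irreducible and that $G=\pi_1M$ is not abelian. Then $\partial M$ is incompressible and $M$ is not a thickened torus. Primed letters refer to a second exterior of the same kind.
\end{conv}

The JSJ tori cut $M$ into \emph{pieces} $M_v$, each of which is Seifert fibred or hyperbolic of finite volume \cite[Ch.~1]{AFW}. The \emph{tori of $M$} are the JSJ tori and the components $\partial_iM$ of $\partial M$. The \emph{tori of $v$} are the components of $\partial M_v$. Every torus separates $Y$, so the dual graph of the decomposition is a finite tree. Put $G_v=\pi_1M_v$ and $P_T=\pi_1T$. We choose base paths along the tree, so that $P_T\subseteq G_v\subseteq G$ whenever $T$ is a torus of $v$.

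Since $Y$ contains neither a Klein bottle nor a non-separating torus, the base of a Seifert piece $M_v$ is orientable and planar. Hence $M_v$ is obtained from $\Sigma\times\mathbb S^1$, where $\Sigma$ is a sphere with $k+n$ holes, by filling $k$ boundary components. Let $a_1,\dots,a_k,x_1,\dots,x_n$ be the components of $\partial\Sigma$, with the boundary orientation, and let $h=h_v$ be the fibre. The fillings kill classes $p_ja_j+q_jh$ with $p_j\geq2$, and
\begin{equation}\label{pres}
G_v=\langle a_j,x_i,h\mid h\text{ central},\ a_j^{p_j}h^{q_j}=1,\ a_1\cdots a_kx_1\cdots x_n=1\rangle .
\end{equation}
The torus $T_i$ of $v$ has basis $(x_i,h)$, and we orient $h$ so that these bases are positive for the orientation of $\partial M_v$. We have $n\geq1$, and $k+n\geq3$ because $M_v$ is neither a solid torus nor a thickened torus. Thus $B_v=G_v/\langle h\rangle$ is a free product of $k+n-1\geq2$ non-trivial cyclic groups. By minimality of the decomposition, the fibres of two adjacent Seifert pieces are not parallel on their common torus. We also read the following off \eqref{pres}.

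\begin{fact}\label{functional}
For all $r_2,\dots,r_n\in\mathbb Q$, there is a morphism $G_v\to\mathbb Q$ sending $h$ to $1$ and $x_i$ to $r_i$ for $i\geq2$. In particular, $h$ has infinite order in $H_1(M_v)$.
\end{fact}

\subsection{Results on profinite completions}

The closure of $G_v$ in $\hG$ is $\hG_v$, and the closure $\oP_T$ of $P_T$ is $H_1(T;\hZ)\cong\hZ^2$ (see \cite{WZ10,Ham} and \cite[\S\S5--6]{Xu1}). The group $\hG$ acts on the profinite Bass--Serre tree $S$ of the decomposition, with quotient the dual tree. The latter lifts to a subtree of $S$, whose vertices $\tilde v$ and edges $\tilde e_T$ have stabilisers $\hG_v$ and $\oP_T$.

\begin{theo}[Wilton--Zalesskii, Wilkes, Xu]\label{JSJ}
For every continuous isomorphism $\Phi:\hG\to\hG'$, there is a $\Phi$-equivariant isomorphism of unoriented profinite trees $S\to S'$.
\end{theo}

This is proved in \cite{WZ19} for closed manifolds. For toral boundary, see \cite[Th.~5.3]{Wil2} and \cite[Th.~5.5]{Xu1}. The last reference makes no assumption on peripheral subgroups, and phrases the result as an isomorphism of graphs of profinite groups.

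\begin{theo}[{\cite[Lem.~4.5]{WZ17}}]\label{maln}
Let $T_1,T_2$ be tori of a hyperbolic piece $v$, and let $g\in\hG_v$. If $\oP_{T_1}\cap g\oP_{T_2}g^{-1}\neq1$, then $T_1=T_2$ and $g\in\oP_{T_1}$.
\end{theo}

\begin{theo}[{\cite[Def.~6.1 and Prop.~16.3]{Xu2}}]\label{Xu}
Let $\Gamma$ and $\Gamma'$ be torsion-free non-uniform lattices in $\mathrm{PSL}_2(\mathbb C)$. Every continuous isomorphism $\widehat\Gamma\to\widehat\Gamma'$ is the completion of an isomorphism $\Gamma\to\Gamma'$, followed by an inner automorphism of $\widehat\Gamma'$.
\end{theo}

\begin{lem}\label{centre}
If $v$ is hyperbolic, then $\hG_v$ has trivial centre. If $v$ is Seifert, then the centre of $\hG_v$ is $\overline{\langle h_v\rangle}\cong\hZ$, and the quotient by the centre is $\widehat B_v$.
\end{lem}

\begin{proof}
In the hyperbolic case, a central element normalises $\oP_T$. By Theorem~\ref{maln} it lies in $\oP_T$, hence in all its conjugates, hence is trivial. In the Seifert case, $\overline{\langle h_v\rangle}\cong\hZ$ by Fact~\ref{functional}, and the quotient $\widehat B_v$ has trivial centre by Fact~\ref{freeprod}.
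\end{proof}

\subsection{Aligned classes}

Let $T$ and $T'$ be oriented tori, and let $A:H_1(T;\hZ)\to H_1(T';\hZ)$ be an isomorphism. Its determinant is the unit defined by $Ac_1\cdot Ac_2=(\det A)\,c_1\cdot c_2$, the dot denoting the intersection form.

\begin{defi}
The map $A$ is \emph{integral} if it sends $H_1(T;\Z)$ onto $H_1(T';\Z)$. A primitive class $c\in H_1(T;\Z)$ is \emph{aligned} if $Ac=\alpha c'$ for some primitive $c'\in H_1(T';\Z)$ and some $\alpha\in\hZ$. Then $\alpha$ is a unit, well defined up to sign, called the \emph{multiplier} of $c$.
\end{defi}

\begin{lem}\label{aligned}
Let $c_1$ and $c_2$ be non-parallel aligned classes, with multipliers $\alpha_1$ and $\alpha_2$. Then $\alpha_1\alpha_2=\pm\det A$. If $\alpha_1$ and $\alpha_2$ belong to $\{\pm1\}$, then $A$ is integral. Conversely, if $A$ is integral, then $\det A=\pm1$ and every primitive class is aligned with multiplier $\pm1$.
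\end{lem}

\begin{proof}
We have $\alpha_1\alpha_2\,(c_1'\cdot c_2')=(\det A)\,(c_1\cdot c_2)$ with $c_1\cdot c_2\neq0$, so the first claim follows from Fact~\ref{Zhat}. If both multipliers are $\pm1$, then $A$ sends a finite-index subgroup of $H_1(T;\Z)$ into $H_1(T';\Z)$. As $\hZ/\Z$ is torsion-free, the matrix of $A$ has integer entries, and its determinant is $\pm1$. The converse is clear.
\end{proof}

\section{Matchings}\label{sec2}

We now replace an isomorphism $\hG\cong\hG'$ by its restrictions to the pieces and to the tori. The goal of this section is Proposition~\ref{realise}, which turns such data into a homeomorphism.

\subsection{Definition and construction}

\begin{defi}
A \emph{matching} between $M$ and $M'$ consists of:
\begin{itemize}
\item bijections $v\mapsto v'$ of pieces and $T\mapsto T'$ of tori, preserving incidence;
\item continuous isomorphisms $\Phi_v:\hG_v\to\hG_{v'}$;
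\item isomorphisms $A_T:H_1(T;\hZ)\to H_1(T';\hZ)$.
\end{itemize}
For each torus $T$ of $v$, we require the restriction of $\Phi_v$ to $\oP_T$ to be $A_T$ followed by conjugation by an element of $\hG_{v'}$. An \emph{interior matching} is defined in the same way, using the JSJ tori only.
\end{defi}

\begin{lem}\label{unique}
If $T_0$ is a component of $\partial M$ lying in $M_v$, then $\tilde v$ is the only vertex of $S$ fixed by $\oP_{T_0}$.
\end{lem}

\begin{proof}
Otherwise $\oP_{T_0}$ fixes an edge at $\tilde v$ (Fact~\ref{trees}), so it is conjugate in $\hG_v$ into $\oP_T$ for some JSJ torus $T$ of $v$. If $v$ is hyperbolic, this contradicts Theorem~\ref{maln}. If $v$ is Seifert, take $T_0=T_1$ and $T=T_2$ in \eqref{pres}. The quotient of $H_1(M_v)$ by the image of $P_T$ is $\bigoplus_j\Z/p_j\oplus\Z^{n-2}$, with the $a_j$ and $x_3,\dots,x_n$ as standard generators. There $x_1$ is minus the sum of these $k+n-2\geq1$ generators, so it is not zero. Hence some finite abelian quotient of $G_v$ kills $P_T$ but not $P_{T_0}$, which is again a contradiction.
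\end{proof}

\begin{prop}\label{construct}
Every continuous isomorphism $\Phi:\hG\to\hG'$ gives an interior matching in which each $\Phi_v$ is a restriction of $\Phi$ followed by a conjugation. If $(\Phi,(g_i))$ is an equivalence of profinite peripheral systems, this extends to a matching with $(\partial_iM)'=\partial_iM'$ and $A_{\partial_iM}=g_i^{-1}\Phi(-)g_i$.
\end{prop}

\begin{proof}
Let $\phi:S\to S'$ be given by Theorem~\ref{JSJ}. It induces an isomorphism of dual trees, which defines $v'$ and $T'$. Write $\phi(\tilde v)=\gamma_v\tilde v'$ and $\phi(\tilde e_T)=\gamma_T\tilde e_{T'}$. Define $\Phi_v$ as $\gamma_v^{-1}\Phi(-)\gamma_v$ on $\hG_v$, and $A_T$ as $\gamma_T^{-1}\Phi(-)\gamma_T$ on $\oP_T$. If $T$ is a JSJ torus of $v$, then comparing endpoints gives $\gamma_T\tilde v'=\gamma_v\tilde v'$. So $\gamma_v^{-1}\gamma_T\in\hG_{v'}$, as required.

For the second claim, we may assume that $P_i$ and $P_i'$ are the subgroups $P_{\partial_iM}$ and $P_{\partial_iM'}$ chosen above, after modifying $g_i$. Let $\partial_iM$ lie in $M_v$. Then $\oP{}'_i=g_i^{-1}\Phi(\oP_i)g_i$ fixes the vertex $g_i^{-1}\gamma_v\tilde v'$. By Lemma~\ref{unique}, $\partial_iM'$ is a torus of $v'$ and this vertex is $\tilde v'$. So $\gamma_v^{-1}g_i\in\hG_{v'}$.
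\end{proof}

\subsection{Hyperbolic and Seifert pieces}

Fix a matching or an interior matching. By Lemma~\ref{centre}, $v$ and $v'$ are both hyperbolic or both Seifert.

\begin{lem}\label{hyp}
If $v$ is hyperbolic, then $\Phi_v$ is induced, up to conjugation, by a homeomorphism $f_v:M_v\to M'_{v'}$. For each torus $T$ of $v$ on which $A_T$ is defined, $f_v$ sends $T$ to $T'$ and induces $A_T$.
\end{lem}

\begin{proof}
The first claim is Theorem~\ref{Xu} combined with Mostow--Prasad rigidity. It follows that the isomorphisms $A_T:\oP_T\to\oP_{T'}$ and $(f_v)_*:\oP_T\to\oP_{f_v(T)}$ differ by conjugation by some $g\in\hG_{v'}$. By Theorem~\ref{maln}, $f_v(T)=T'$ and $g$ lies in the abelian group $\oP_{T'}$, so they coincide.
\end{proof}

If $v$ is Seifert, Lemma~\ref{centre} gives a unit $\lambda_v$ with $\Phi_v(h_v)=h_{v'}^{\lambda_v}$. So $h_v$ is aligned, with multiplier $\lambda_v$, on each torus of $v$ on which $A_T$ is defined. The next lemma is a planar version of the analysis of scale factors in \cite{Wil1}.

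\begin{lem}\label{seif}
Let $v$ be Seifert, and suppose that $T\mapsto T'$ is a bijection from all the tori of $v$ to all the tori of $v'$. Then $k=k'$ and, after renumbering, $p_j=p_j'$. Moreover, there are a unit $\mu_v$ and elements $s_i,t_j\in\hZ$ such that
\begin{equation}\label{eqseif}
A_{T_i}(x_i)=\mu_vx_i'+s_ih',\qquad p_jt_j=\mu_vq_j'-\lambda_vq_j,\qquad \sum_is_i+\sum_jt_j=0 .
\end{equation}
In particular, $\det A_{T_i}=\lambda_v\mu_v$ for every $i$.
\end{lem}

\begin{proof}
Write $A_{T_i}(x_i)=\mu_ix_i'+s_ih'$. Each $\mu_i$ is a unit, since $A_{T_i}$ is invertible. The map $\Phi_v$ induces an isomorphism $\widehat B_v\to\widehat B_{v'}$. By Fact~\ref{freeprod}, the subgroups $\langle a_j\rangle\cong\Z/p_j$ represent, without repetition, the conjugacy classes of maximal non-trivial finite subgroups of $\widehat B_v$. So $k=k'$ and, after renumbering, $p_j=p'_j$ and $a_j$ is sent to a conjugate of $(a_j')^{\nu_j}$ for some $\nu_j\in\Z/p_j$.

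The abelianisation of $\widehat B_{v'}$ is the quotient of $\bigoplus_j\Z/p_j\oplus\hZ^n$ by the multiples of $(1,\dots,1)$. The relation $\sum a_j+\sum x_i=0$ shows that $(\nu_1,\dots,\nu_k,\mu_1,\dots,\mu_n)$ is such a multiple. So the $\mu_i$ have a common value $\mu_v$, and $\nu_j\equiv\mu_v \pmod{p_j}$.

Hence $\Phi_v(a_j)$ is conjugate in $\hG_{v'}$ to $(a_j')^{\mu_v}(h')^{t_j}$ for some $t_j\in\hZ$. Taking $p_j$-th powers gives $-\lambda_vq_j=-\mu_vq_j'+p_jt_j$. Finally, in the abelianisation of $\hG_{v'}$, the image of the relation $\sum a_j+\sum x_i=0$ reduces to $(\sum s_i+\sum t_j)h'=0$. Fact~\ref{functional} then gives the last equation.
\end{proof}

\begin{lem}\label{seifreal}
In Lemma~\ref{seif}, suppose that $\lambda_v,\mu_v\in\{\pm1\}$ and that all the $A_{T_i}$, except possibly one, are integral. Then some homeomorphism $f_v:M_v\to M'_{v'}$ sends each $T_i$ to $T_i'$ and induces $A_{T_i}$.
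\end{lem}

\begin{proof}
By \eqref{eqseif} we have $p_jt_j\in\Z$, so $t_j\in\Z$. All the $s_i$ but one are integers by hypothesis, and so is the last by \eqref{eqseif}. Choose a homeomorphism $\psi:\Sigma\to\Sigma'$ of degree $\mu_v$ which respects the numbering of the boundary curves. Since $\sum s_i+\sum t_j=0$, there is a map $\tau:\Sigma\to\mathbb S^1=\mathbb R/\Z$ of degree $s_i$ on $x_i$ and $t_j$ on $a_j$. The homeomorphism
\[
\Sigma\times\mathbb S^1\to\Sigma'\times\mathbb S^1,\qquad(z,y)\mapsto(\psi(z),\lambda_vy+\tau(z))
\]
induces $A_{T_i}$ on $T_i$. It sends $p_ja_j+q_jh$ to $\mu_vp_ja_j'+(p_jt_j+\lambda_vq_j)h'=\mu_v(p_ja_j'+q_j'h')$, so it extends over the filling solid tori.
\end{proof}

\subsection{Realising a matching}

Now fix a matching. Orient the tori of $v$ and $v'$ as boundaries of $M_v$ and $M'_{v'}$. By Lemmas~\ref{hyp} and~\ref{seif}, $\det A_T$ is the same for all the tori $T$ of $v$. Viewing a JSJ torus from its other side reverses the orientations of both $T$ and $T'$, which does not change $\det A_T$. Since $M$ is connected, all these determinants are equal.

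\begin{defi}
Their common value $\delta\in\hZ^\times$ is the \emph{degree} of the matching.
\end{defi}

Thus $\lambda_v\mu_v=\delta$ for each Seifert piece, and $\delta=\pm1$ if there is a hyperbolic piece.

\begin{prop}\label{realise}
Suppose that $A_T$ is integral for at least one torus $T$ of $M$, and for all components of $\partial M$ except possibly one. Then some homeomorphism $M\to M'$ sends each torus $T$ to $T'$ and induces $A_T$.
\end{prop}

\begin{proof}
We have $\delta=\pm1$. Call a piece \emph{good} if $A_T$ is integral for one of its tori. We claim that $A_T$ is then integral for all its JSJ tori. For a hyperbolic piece this is Lemma~\ref{hyp}. Let $v$ be a good Seifert piece. Then $\lambda_v=\pm1$ by Lemma~\ref{aligned}, and so $\mu_v=\pm1$. Let $T$ be a torus between $v$ and a piece $u$. If $u$ is hyperbolic, then $A_T$ is integral. If $u$ is Seifert, then $h_u$ is aligned and not parallel to $h_v$. By Lemma~\ref{aligned}, its multiplier is $\pm\delta/\lambda_v=\pm1$, and $A_T$ is integral. This proves the claim.

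It follows that neighbours of good pieces are good, so all pieces are good. Lemmas~\ref{hyp} and~\ref{seifreal} now give a homeomorphism $f_v$ for every $v$. On each JSJ torus, the two homeomorphisms coming from the two sides induce the same map in homology, so they are isotopic. After an isotopy supported in collars, the $f_v$ glue together.
\end{proof}

\section{The degree of a matching}\label{sec3}

This section contains the main step of the paper. We fix a matching which \emph{preserves meridians}, in the sense that $A_{\partial_iM}(m_i)=m_i'$ for all $i$, and we show that its degree is $\pm1$.

\subsection{Splitting classes}

A torus $T$ of $M$ cuts $Y$ into two \emph{sides} $W$ and $W^*$. By Mayer--Vietoris, the map $H_1(T)\to H_1(W)\oplus H_1(W^*)$ is an isomorphism. Each summand has positive rank, being the first homology of a compact orientable $3$-manifold bounded by a torus. So both are infinite cyclic. Hence $H_1(T)\to H_1(W)$ is onto, and its kernel is generated by a primitive class $c(W)$. We call $c(W)$ and $c(W^*)$ the \emph{splitting classes} of $T$. They form a basis of $H_1(T)$, familiar from the theory of splicing \cite{EN}. If $W$ is the tubular neighbourhood of the $i$-th component of $L$, then $c(W)=\pm m_i$.

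\begin{lem}\label{splitting}
Both splitting classes of every torus $T$ are aligned.
\end{lem}

\begin{proof}
For the meridians this is our hypothesis. Any other side $W$ is a union of pieces, forming a subtree, and of tubular neighbourhoods of components of $L$. By Mayer--Vietoris, $H_1(W;\hZ)$ is obtained from $\bigoplus_{M_v\subseteq W}\hG_v^{\mathrm{ab}}$ in two steps. First identify the two images of the homology of each JSJ torus interior to $W$. Then kill the meridians of the components of $L$ contained in $W$. The corresponding side $W'$ of $T'$ has the same description, and the $\Phi_v$ respect all these relations. So they induce an isomorphism $H_1(W;\hZ)\cong H_1(W';\hZ)$ compatible with $A_T$. Therefore $A_T$ sends the kernel $\hZ\,c(W)$ onto $\hZ\,c(W')$.
\end{proof}

\subsection{Meridians force the degree}

\begin{prop}\label{degree}
A matching which preserves meridians has degree $\pm1$.
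\end{prop}

\begin{proof}
Suppose that $\delta\neq\pm1$. Then every piece is Seifert. By Lemma~\ref{aligned},
\begin{equation}\label{other}
\text{on a torus of $v$, an aligned class not parallel to $h_v$ has multiplier $\pm\mu_v$.}
\end{equation}

\emph{Step 1: colouring the pieces.} Call $v$ \emph{red} if $\lambda_v=\pm1$, and \emph{blue} if $\mu_v=\pm1$. No piece has both colours, since $\lambda_v\mu_v=\delta$. The meridian $m_i$ has multiplier $1$. So the piece $v$ containing $\partial_iM$ is red if $m_i$ is parallel to $h_v$, and blue otherwise, by \eqref{other}. If $u$ and $v$ are adjacent, then \eqref{other} gives $\lambda_u=\pm\mu_v$ and $\mu_u=\pm\lambda_v$. Hence every piece has exactly one colour, and adjacent pieces have different colours. In particular, $\lambda_v\neq\pm\mu_v$ for all $v$.

\emph{Step 2: special tori.} Let $T$ be a torus of $v$. If neither splitting class of $T$ were parallel to $h_v$, then Lemma~\ref{splitting}, \eqref{other} and Lemma~\ref{aligned} would give $\mu_v^2=\pm\delta=\pm\lambda_v\mu_v$. This contradicts Step~1. So $h_v$ is null-homologous in exactly one side of $T$. Call $T$ \emph{special for $v$} if this is the side that does not contain $M_v$.

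If $T$ lies between $u$ and $v$, then $h_u$ and $h_v$ are not parallel, so they are null-homologous in opposite sides of $T$. Thus $T$ is special for $u$ if and only if it is special for $v$, and we simply call it \emph{special}. By Step~1, a component of $\partial M$ is special if and only if it lies in a red piece.

\emph{Step 3: every piece has a special torus and a non-special one.} Let $T_1,\dots,T_n$ be the tori of $v$, and let $W_i$ be the side of $T_i$ that does not contain $M_v$. In homology, attaching $W_i$ to $M_v$ amounts to killing $c(W_i)$. If all the $T_i$ are special, then
\[
H_1(Y)=H_1(M_v)/\langle h_v\rangle=B_v^{\mathrm{ab}}\neq0,
\]
which is false. Suppose instead that none of them is special. Then $c(W_i)=\alpha_ix_i+\beta_ih_v$ with integers $\alpha_i\neq0$ and $\beta_i$. By Fact~\ref{functional}, some morphism $H_1(M_v)\to\mathbb Q$ sends $h_v$ to $1$ and kills $c(W_2),\dots,c(W_n)$. So $h_v$ is not null-homologous in $M_v\cup W_2\cup\dots\cup W_n$, which is the side of $T_1$ containing $M_v$. By Step~2, $T_1$ is special, a contradiction.

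\emph{Step 4: an infinite path.} Start in any piece. Leave each blue piece through a special torus, and each red piece through a non-special torus. Such tori exist by Step~3, and they are not in $\partial M$ by Step~2. So we always arrive in a new piece, of the other colour. The tori that we cross are alternately special and non-special, so consecutive ones are distinct. We obtain an infinite path without backtracking in the dual tree. This is impossible, since that tree is finite.
\end{proof}

\begin{theo}\label{rigid}
For every matching which preserves meridians, some homeomorphism $M\to M'$ sends each torus $T$ to $T'$ and induces $A_T$.
\end{theo}

\begin{proof}
On $\partial_iM$, the meridian has multiplier $1$. The other splitting class is aligned by Lemma~\ref{splitting}, and its multiplier is $\pm\delta=\pm1$ by Lemma~\ref{aligned} and Proposition~\ref{degree}. So every $A_{\partial_iM}$ is integral, and Proposition~\ref{realise} applies.
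\end{proof}

\subsection{Links in homology spheres}\label{secC}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The group $H_1(Y';\hZ)$ is the quotient of $(\hG')^{\mathrm{ab}}$ by the meridians. So it is isomorphic to $H_1(Y;\hZ)=0$, and $Y'$ is a homology sphere too. By residual finiteness, $G$ and $G'$ are both abelian or both non-abelian.

If they are non-abelian, Proposition~\ref{construct} and Theorem~\ref{rigid} give a homeomorphism $f:M\to M'$ between the exteriors which induces $g_i^{-1}\Phi(-)g_i$ on each $P_i$.

If they are abelian, then $M$ and $M'$ are both solid tori or both thickened tori. The meridians form bases of $G$ and $G'$, and $\Phi$ is the completion of the isomorphism $m_i\mapsto m_i'$. This isomorphism is induced by a homeomorphism $f$ sending each $\partial_iM$ to $\partial_iM'$. For thickened tori, use a linear map of the torus. For solid tori, the curves $m_1$ and $m_1'$ are longitudes, and after twisting along a disc we may assume that $f$ sends one to the other.

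In all cases, $f$ sends each oriented meridian to the corresponding one. So it extends over the tubular neighbourhoods to a homeomorphism $(Y,L)\to(Y',L')$. An oriented meridian has linking number $+1$ with its component. Hence the extension preserves the orientation of a component if and only if it preserves the ambient orientation.
\end{proof}

\section{Colourings of links}\label{sec4}

We return to links in $\mathbb S^3$. We first reduce Theorem~\ref{thmA} to the non-split case, and then refine the argument to keep track of longitudes.

\subsection{Split factors}

\begin{lem}\label{factors}
An equivalence between the profinite peripheral systems of $L$ and $L'$ sends the split factors of $L$ to those of $L'$. It induces an equivalence between the systems of corresponding factors.
\end{lem}

\begin{proof}
Let $I$ be a non-empty set of components. The completed group of the sublink $L_I$ is the quotient of $\hG$ by the closed normal subgroup generated by the $m_j$ for $j\notin I$. Its peripheral system is the image of the $(\oP_i,m_i)$ for $i\in I$. So the equivalence descends to an equivalence between the systems of $L_I$ and $L'_I$.

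Now consider any link with $n$ components and $r$ split factors. Its group $G$ is the free product of the groups of the factors, whose exteriors are aspherical. By Alexander duality, $H^2(G;\mathbb F_2)$ has dimension $n-r$. By Fact~\ref{good}, so does $H^2(\hG;\mathbb F_2)$. Hence $L_I$ is non-split if and only if $L_I'$ is, and the maximal non-split sublinks correspond.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The implication $(5)\Rightarrow(4)$ is classical \cite{FR}, and $(4)\Rightarrow(1)$ is clear. The main theorem of \cite{Dar} states that, for finitely generated quandles, having equally many morphisms to each finite quandle, having isomorphic profinite completions, and having equivalent completed peripheral systems are equivalent conditions. For link quandles, this is $(1)\Leftrightarrow(2)\Leftrightarrow(3)$.

Assume $(3)$. Non-split links have irreducible exteriors, so by Lemma~\ref{factors} we can apply Theorem~\ref{thmC} to each pair of corresponding split factors. An orientation-preserving homeomorphism of $\mathbb S^3$ is isotopic to the identity. So each factor of $L'$ is isotopic to the corresponding factor of $L$, or to its reversed mirror image. A link is determined by its split factors, whence $(5)$.
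\end{proof}

\subsection{Cocycle invariants}

We write quandle laws on the left, so that each $x\qd(-)$ is an automorphism. A \emph{$2$-cocycle} on a quandle $X$, with values in an abelian group $\Lambda$, is a map $\theta:X^2\to\Lambda$ such that
\[
\theta(x,x)=0\qquad\text{and}\qquad\theta(x,y\qd z)+\theta(y,z)=\theta(x\qd y,x\qd z)+\theta(x,z).
\]
Let $c:Q_L\to X$ be a colouring of a diagram of $L$. A crossing of sign $\varepsilon$, with over-arc $a$ and under-arcs $b$ and $a\qd b$, contributes $\varepsilon\,\theta(c(a),c(b))$. Here $b$ is the incoming arc when $\varepsilon=1$. The \emph{weight} of $c$ is the sum of these contributions. For finite $X$, the \emph{cocycle invariant} is the multiset of the weights of all colourings. It is an isotopy invariant \cite{CJKLS}.

Let $b_i\in Q_L$ be an arc of the $i$-th component, with Wirtinger generator $m_i$. Travelling once along this component from $b_i$, we pass under arcs $a_1,\dots,a_r$, at crossings of signs $\varepsilon_1,\dots,\varepsilon_r$. Put $w_i=a_r^{\varepsilon_r}\cdots a_1^{\varepsilon_1}\in G$. This is the class of an oriented parallel of the component, up to an inversion that depends only on conventions and not on the link. In particular, $P_i=\langle m_i,w_i\rangle$. Recall that $Q_L=\bigsqcup_iG/P_i$, with $b_i$ corresponding to the trivial coset \cite{Joy}.

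Let $F$ be a finite group, with abelian subgroups $H_j$ and elements $z_j\in H_j$. Consider the quandle $X=\bigsqcup_jF/H_j$, with law $x\qd y=\partial(x)\,y$, where $\partial(gH_j)=gz_jg^{-1}$. A colouring $c:Q_L\to X$ defines a morphism $\rho:G\to F$, sending the Wirtinger generator of an arc $a$ to $\partial(c(a))$, and $c$ is $\rho$-equivariant. If $c(b_i)=g_iH_{u(i)}$, then
\begin{equation}\label{col}
g_i^{-1}\rho(m_i)g_i=z_{u(i)}\qquad\text{and}\qquad g_i^{-1}\rho(P_i)g_i\subseteq H_{u(i)}.
\end{equation}
The next lemma adapts to links a construction of Eisermann \cite{Eis}.

\begin{lem}\label{cocycle}
There is a $2$-cocycle on $X$, with values in $\Lambda=\bigoplus_jH_j/\langle z_j\rangle$, for which the weight of each colouring $c$ as above is the sum over $i$ of the classes of $g_i^{-1}\rho(w_i)g_i$ in $H_{u(i)}/\langle z_{u(i)}\rangle$.
\end{lem}

\begin{proof}
Choose a representative $s(y)\in F$ of each coset $y\in X$. For $g\in F$ and $y\in F/H_j$, let $\omega(g,y)\in\Lambda$ be the class of $s(gy)^{-1}g\,s(y)$ in $H_j/\langle z_j\rangle$. Then
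\[
\omega(gg',y)=\omega(g,g'y)+\omega(g',y).
\]
Put $\theta(x,y)=\omega(\partial(x),y)$. For $y\in F/H_j$, the element $\theta(y,y)$ is the class of $z_j$, which is zero. The cocycle identity follows from $\partial(x)\partial(y)=\partial(x\qd y)\partial(x)$.

A crossing of sign $\varepsilon$, with over-arc $a$ and incoming under-arc $b$, contributes $\omega(\rho(a)^\varepsilon,c(b))$ to the weight. So the crossings where the $i$-th component passes below contribute $\omega(\rho(w_i),c(b_i))$ in total. Since $\rho(w_i)$ fixes $c(b_i)$ and $H_{u(i)}$ is abelian, this is the class of $g_i^{-1}\rho(w_i)g_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose that $L$ and $L'$ have the same cocycle invariants. Colourings by the trivial quandle with two elements show that they have the same number of components. The image of a colouring is a subquandle. So, by induction on $\#X$, the multisets of weights of \emph{surjective} colourings also agree, for every $X$ and $\theta$.

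Let $F$ be a finite quotient of $G'$, and let $H_j$, $z_j$ and $y_j$ be the images of $P_j'$, $m_j'$ and $w_j'$. Form $X$ and $\theta$ as in Lemma~\ref{cocycle}. The projection $Q_{L'}\to X$ is a surjective colouring of weight $(y_j)_j$. So $L$ has a surjective colouring of the same weight. The corresponding $\rho$ is onto, because the conjugates of the $z_j$ generate $F$. The corresponding $u$ is onto, hence bijective. Comparing weights, we get
\begin{equation}\label{long}
g_i^{-1}\rho(w_i)g_i\in y_{u(i)}\langle z_{u(i)}\rangle\qquad\text{for all }i.
\end{equation}

We now use the compactness argument of \cite{DFPR}. For each $F$, consider the set of triples $(\rho,u,(g_i))$, with $\rho$ onto and $u$ bijective, that satisfy \eqref{col} and \eqref{long}. These sets are finite and non-empty, and they form a projective system. Take an element of the limit, and renumber the components so that $u$ is the identity. We get a continuous surjection $\Phi:\hG\to\hG'$ and elements $g_i\in\hG'$ with
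\begin{equation}\label{limit}
g_i^{-1}\Phi(m_i)g_i=m_i'\qquad\text{and}\qquad g_i^{-1}\Phi(w_i)g_i\in w_i'\,\overline{\langle m_i'\rangle}.
\end{equation}
By symmetry there is also a continuous surjection $\hG'\to\hG$, so $\Phi$ is an isomorphism (Fact~\ref{hopf}). Since $P_i=\langle m_i,w_i\rangle$, the pair $(\Phi,(g_i))$ is an equivalence of profinite peripheral systems.

By Lemma~\ref{factors}, it induces equivalences between corresponding split factors, and these still satisfy \eqref{limit}. Let $f$ be the homeomorphism given by Theorem~\ref{thmC} for such a pair of factors. If they are unknots, they are isotopic. Otherwise $P_i=H_1(\partial_iM)$, and \eqref{limit} shows that $f$ preserves the orientation of the boundary tori. So $f$ preserves the orientations of $\mathbb S^3$ and of the components, and the two factors are isotopic. Hence so are $L$ and $L'$.
\end{proof}

\section{Forgetting the peripheral system}\label{sec5}

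In this last section we prove the two halves of Theorem~\ref{thmD}. The construction used for the second half also shows the limits of Theorem~\ref{thmC}.

\subsection{Knot groups}

\begin{prop}\label{knots}
Let $K$ and $K'$ be knots in $\mathbb S^3$. If $\hG\cong\hG'$, then $G\cong G'$.
\end{prop}

\begin{proof}
If $K$ is trivial, this follows from residual finiteness. If all pieces of its exterior $M$ are Seifert, it is known: see \cite[Th.~1.5]{BF} for torus knots and \cite[Th.~4.1]{Wil3} for the other graph knots. So assume that $M$ has a hyperbolic piece. Both groups are then non-abelian, and Proposition~\ref{construct} gives an interior matching.

Let $v$ be the piece containing $\partial M$. A JSJ torus cuts $M$ into two parts. By Alexander duality, the part containing $\partial M$ has first Betti number $2$, and the other has first Betti number $1$. As in Lemma~\ref{splitting}, an interior matching identifies the first homology groups over $\hZ$ of corresponding parts. Hence $v'$ is the piece containing $\partial M'$.

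Suppose that $v$ is hyperbolic. The homeomorphism $f_v$ of Lemma~\ref{hyp} matches up the JSJ tori of $v$ and $v'$, so it sends $\partial M$ to $\partial M'$. Setting $A_{\partial M}=(f_v)_*$, we obtain a matching, and $M\cong M'$ by Proposition~\ref{realise}.

Suppose that $v$ is Seifert. The closure of $M-M_v$ is a disjoint union of exteriors $E_1,\dots,E_r$ of non-trivial knots $K_1,\dots,K_r$. We may assume that $E_1$ contains a hyperbolic piece. There are two possibilities \cite[Th.~4.18]{Bud}:
\begin{itemize}
\item $r=1$, and $K$ is a cable of $K_1$, isotopic to a curve of class $\pm h_v$ on $\partial E_1$;
\item $r\geq2$, and $K$ is a connected sum of the $K_j$. The fibre $h_v$ is a meridian of each $K_j$, and $G$ is the amalgamated product of the $\pi_1E_j$ over $\langle h_v\rangle$.
\end{itemize}
The same holds for $K'$, with the same $r$. The interior matching restricts to matchings between $E_j$ and $E_j'$, with $A_{\partial E_j}(h_v)=\lambda_vh_{v'}$. By Lemma~\ref{hyp} and Proposition~\ref{realise}, a homeomorphism $f:E_1\to E_1'$ induces $A_{\partial E_1}$. In particular, $\lambda_v=\pm1$.

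If $r=1$, then $f$ extends to $\mathbb S^3$ by the Gordon--Luecke theorem \cite{GL}. It sends $h_v$ to $\pm h_{v'}$, so it sends $K$ to $K'$ up to isotopy and orientations. If $r\geq2$, orient $K_j$ and $K_j'$ so that their meridians are $h_v$ and $\lambda_vh_{v'}$. The matchings between $E_j$ and $E_j'$ then preserve meridians. Theorem~\ref{rigid} gives isomorphisms $\pi_1E_j\cong\pi_1E_j'$, all sending $h_v$ to $h_{v'}^{\lambda_v}$. Together they define an isomorphism $G\cong G'$.
\end{proof}

Prime knots with isomorphic groups agree up to mirror image and reversal \cite{Whi,GL}. This proves the assertions of Theorem~\ref{thmD} about knots.

\subsection{Two counter-examples}

Both examples use Hempel's idea \cite{Hem} of comparing the mapping tori of two powers of a periodic map. Let $\varphi$ be the rotation of the unit disc by $2\pi/5$. Let $D$ be this disc with five small holes, permuted cyclically by $\varphi$. Then $\varphi$ acts on $F=\pi_1(D,0)$ with order $5$. Let $c\in F$ represent the outer boundary, and let $z\in F$ represent the boundary of a hole.

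For $e\in\{1,2\}$, let $N_e$ be the mapping torus of $\varphi^e$, with group $\Pi_e=F\rtimes\langle t_e\rangle$. It is the exterior in $\mathbb S^3$ of the torus knot $T(5,e)$ together with its braid axis. The curve $c$ is a longitude of the axis, and $z$ is a meridian of the knot. The suspension flow is a Seifert fibration of $N_e$ over an annulus, with regular fibre $t_e^5$. It has one exceptional fibre, with $p_1=5$ and $eq_1\equiv\pm1\pmod5$. So $q_1\equiv\pm1$ for $N_1$, and $q_1\equiv\pm2$ for $N_2$. By \eqref{eqseif},
\begin{equation}\label{nomatch}
\text{no matching between $N_1$ and $N_2$ has both $\lambda$ and $\mu$ in $\{\pm1\}$.}
\end{equation}
In particular, $N_1$ and $N_2$ are not homeomorphic.

On the other hand, $\widehat\Pi_e=\widehat F\rtimes\hZ$. Choose a unit $\kappa\in\hZ$ with $\kappa\equiv2\pmod5$. The identity of $\widehat F$ and the assignment $t_2\mapsto t_1^\kappa$ define an isomorphism $\Theta:\widehat\Pi_2\to\widehat\Pi_1$.

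\begin{ex}[Links in $\mathbb S^2\times\mathbb S^1$]\label{exS2S1}
Filling $N_e$ along $c$ and $z$ gives $\mathbb S^2\times\mathbb S^1$. The cores of the fillings form a link with exterior $N_e$ and meridians $c$ and $z$. Both groups $\Pi_e/\langle t_e^5\rangle$ are equal to the group $B=F\rtimes\langle\varphi\rangle$ of the orbifold $D/\langle\varphi\rangle$, and $\Theta$ commutes with the projections onto $\widehat B$. The closed peripheral subgroups of $\widehat\Pi_e$ are the preimages of the closed boundary subgroups of $\widehat B$, so $\Theta$ preserves them. It also fixes $c$ and $z$. So the two links have equivalent profinite peripheral systems, although their irreducible exteriors are not homeomorphic.
\end{ex}

\begin{ex}[Link groups]
Let $L_e\subset\mathbb S^3$ be the four-component link formed by $T(5,e)$, a meridian circle of it, and two unlinked parallel copies of its axis. Its exterior has three JSJ pieces. The middle one is $N_e$. The other two are products of a pair of pants with a circle, with fibres $c$ and $z$. Its group is
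\[
G_e=\langle\,\Pi_e,x,y\mid[x,c]=[y,z]=1\,\rangle .
\]
Since $\Theta$ fixes $c$ and $z$, it extends to an isomorphism $\hG_2\cong\hG_1$ fixing $x$ and $y$.

Suppose that there is an isomorphism $\alpha:G_1\to G_2$. By Proposition~\ref{construct}, its completion gives an interior matching. This sends middle piece to middle piece, so it restricts to a matching between $N_1$ and $N_2$. The group $H_1(G_e)$ is free abelian on $z,t_e,x,y$, and the fibres of the three pieces have non-zero classes $5t_e$, $\pm5z$ and $z$. For each piece $u$, we have $\alpha_*[h_u]=\lambda_u[h_{u'}]$ with both classes integral, so $\lambda_u=\pm1$ by Fact~\ref{Zhat}. If $v$ is the middle piece and $u$ is a neighbour, Lemma~\ref{aligned} gives $\lambda_v\mu_v=\pm\lambda_v\lambda_u$. So $\mu_v=\pm1$ as well, contradicting \eqref{nomatch}. Hence $G_1\not\cong G_2$, which completes the proof of Theorem~\ref{thmD}.
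\end{ex}

\appendix
\section{Classical facts on profinite groups}

\begin{fact}\label{Zhat}
The groups $\hZ$ and $\hZ/\Z$ are torsion-free, and $\Z\cap\hZ^\times=\{\pm1\}$. Consequently, if $\alpha\in\hZ^\times$ and $\alpha a\in\Z$ for some non-zero integer $a$, then $\alpha=\pm1$.
\end{fact}

\begin{fact}[\cite{HR}]\label{freeprod}
In a free profinite product of finitely many profinite groups, every finite subgroup is conjugate into a factor, and the centraliser of a non-trivial element of a factor lies in that factor. In particular, the centre is trivial if at least two factors are non-trivial.
\end{fact}

\begin{fact}[{\cite[Th.~4.1.5 and Prop.~2.1.6]{Rib}}]\label{trees}
Let a profinite group act on a profinite tree whose edge set is closed, such as the tree of a finite graph of profinite groups. If it fixes two distinct vertices, then it fixes an edge incident to each of them.
\end{fact}

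\begin{fact}[{\cite[Prop.~2.5.2]{RZ}}]\label{hopf}
A continuous surjective endomorphism of a topologically finitely generated profinite group is an automorphism.
\end{fact}

\begin{fact}[{see \cite{AFW}}]\label{good}
The group $G$ of a compact $3$-manifold is residually finite. It is also good in the sense of Serre: the map $H^*(\hG;V)\to H^*(G;V)$ is an isomorphism for every finite $G$-module $V$.
\end{fact}

\begin{thebibliography}{CJKLS03}\small
\bibitem[AFW15]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, EMS, 2015.
\bibitem[BS26]{BS} I.~Biswas and S.~Singh, Recognizing oriented knots from finite quotients with one marked element, arXiv:2610.13260.
\bibitem[BF20]{BF} M.~Boileau and S.~Friedl, The profinite completion of 3-manifold groups, fiberedness and the Thurston norm, \emph{Ann. of Math. Stud.} 205 (2020), 21--44.
\bibitem[Bud06]{Bud} R.~Budney, JSJ-decompositions of knot and link complements in $S^3$, \emph{Enseign. Math.} 52 (2006).
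\bibitem[CJKLS03]{CJKLS} J.~S. Carter, D.~Jelsovsky, S.~Kamada, L.~Langford and M.~Saito, Quandle cohomology and state-sum invariants of knotted curves and surfaces, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem[CDS16]{CDS} W.~E. Clark, L.~A. Dunning and M.~Saito, Computation of quandle 2-cocycle knot invariants without explicit 2-cocycles, arXiv:1607.04348.
\bibitem[CESY14]{CESY} W.~E. Clark, M.~Elhamdadi, M.~Saito and T.~Yeatman, Quandle colorings of knots and applications, \emph{J. Knot Theory Ramifications} 23 (2014).
\bibitem[Dar26]{Dar} J.~Darn\'e, Profinite rigidity and quandle colourings, arXiv:2610.06485.
\bibitem[DFPR82]{DFPR} J.~D. Dixon, E.~W. Formanek, J.~C. Poland and L.~Ribes, Profinite completions and isomorphic finite quotients, \emph{J. Pure Appl. Algebra} 23 (1982).
\bibitem[EN85]{EN} D.~Eisenbud and W.~Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Ann. of Math. Stud. 110, 1985.
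\bibitem[Eis07]{Eis} M.~Eisermann, Knot colouring polynomials, \emph{Pacific J. Math.} 231 (2007).
\bibitem[FR92]{FR} R.~Fenn and C.~Rourke, Racks and links in codimension two, \emph{J. Knot Theory Ramifications} 1 (1992).
\bibitem[GL89]{GL} C.~Gordon and J.~Luecke, Knots are determined by their complements, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem[Ham01]{Ham} E.~Hamilton, Abelian subgroup separability of Haken 3-manifolds and closed hyperbolic $n$-orbifolds, \emph{Proc. London Math. Soc.} 83 (2001).
\bibitem[Hem14]{Hem} J.~Hempel, Some 3-manifold groups with the same finite quotients, arXiv:1409.3509.
\bibitem[HR85]{HR} W.~Herfort and L.~Ribes, Torsion elements and centralizers in free products of profinite groups, \emph{J. Reine Angew. Math.} 358 (1985).
\bibitem[Hou26]{Hou} Y.~Hou, Cubical residual complexes and profinite rigidity of real hyperbolic lattices, arXiv:2609.16020.
\bibitem[Joy82]{Joy} D.~Joyce, A classifying invariant of knots, the knot quandle, \emph{J. Pure Appl. Algebra} 23 (1982).
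\bibitem[Mat82]{Mat} S.~Matveev, Distributive groupoids in knot theory, \emph{Mat. Sb.} 119 (1982).
\bibitem[Rib17]{Rib} L.~Ribes, \emph{Profinite graphs and groups}, Springer, 2017.
\bibitem[RZ10]{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.
\bibitem[Whi87]{Whi} W.~Whitten, Knot complements and groups, \emph{Topology} 26 (1987).
\bibitem[Wil18a]{Wil1} G.~Wilkes, Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds, \emph{J. Algebra} 502 (2018).
\bibitem[Wil18b]{Wil2} G.~Wilkes, Profinite completions, cohomology and JSJ decompositions of compact 3-manifolds, arXiv:1802.09282.
\bibitem[Wil19]{Wil3} G.~Wilkes, Profinite rigidity of graph manifolds, II: knots and mapping classes, \emph{Israel J. Math.} 233 (2019).
\bibitem[WZ10]{WZ10} H.~Wilton and P.~Zalesskii, Profinite properties of graph manifolds, \emph{Geom. Dedicata} 147 (2010).
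\bibitem[WZ17]{WZ17} H.~Wilton and P.~Zalesskii, Distinguishing geometries using finite quotients, \emph{Geom. Topol.} 21 (2017).
\bibitem[WZ19]{WZ19} H.~Wilton and P.~Zalesskii, Profinite detection of 3-manifold decompositions, \emph{Compos. Math.} 155 (2019).
\bibitem[Xu24]{Xu1} X.~Xu, Profinite almost rigidity in 3-manifolds, arXiv:2410.16002.
\bibitem[Xu26]{Xu2} X.~Xu, Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$, arXiv:2608.07350.
\end{thebibliography}

\end{document}
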